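\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}
\newcommand{\RR}{\mathbf R}
\newcommand{\UU}{\mathbf U}
\newcommand{\EE}{\mathbb E}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{The Optimal First-Order Rate for Nonconvex Constrained Optimization in Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
First-order primal-dual methods for nonconvex, nonsmooth problems with nonlinear constraints reduce the KKT residual at the rate $k^{-1/2}$ in $k$ iterations. The lower bounds that match this rate let the number of variables grow with $k$, so they do not say what is possible for a problem of a given size. We study this question for the model of Zhu, Zhao and Zhang, with $n$ free variables in a bounded set. A randomized method built from linearized Lagrangian steps finds an $\eps$-stationary point in $O(\eps^{-2n/(n+4)})$ expected oracle calls, that is, at the rate $k^{-1/2-2/n}$. For every $n\ge7$ we prove that no method, randomized or not, improves on this by more than a constant factor. The lower bound holds already for smooth minimization over a cube. For $n\ge 7$ this determines the randomized query complexity of finding stationary points in fixed dimension. That question goes back to Vavasis (1993), and to our knowledge it had been answered only for $n\le2$.

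\bigskip
\noindent{\bf Keywords:} nonconvex constrained optimization, first-order method, primal-dual method, oracle complexity, lower bound, fixed dimension.
\end{abstract}

\section{Introduction}

\subsection{Nonconvex constrained optimization with $n$ free variables}

We consider the problem
\[
\begin{array}{lll}
\mbox{(P)} &\min & G(u,v)+J(u)+H(v)\\
 &\mbox{s.t.} & \Theta(u)+Bv=0,\quad u\in\UU\subseteq\RR^n,\quad v\in\RR^d .
\end{array}
\]
The functions $G$, $H$ and the mapping $\Theta$ are smooth, $J$ is lower semicontinuous, and none of them need be convex. The set $\UU$ is convex, and the image of $\Theta$ lies in that of the matrix $B$. Zhu, Zhao and Zhang~\cite{ZZZ} proposed a linearized augmented Lagrangian method for (P), and proved that its best KKT residual after $k$ iterations is $o(1/\sqrt k)$.

That statement concerns a fixed problem as $k\to\infty$. The examples that make $k^{-1/2}$ optimal are of a different kind, because their dimension increases with $k$. We therefore ask: {\it what is the best rate that a first-order method can guarantee for (P) when $n$ is fixed?}

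\subsection{Motivating examples}

\subsubsection{Empirical risk minimization}
A model with $n$ parameters is fitted to $m$ observations by solving
\[
\min\ \frac1m\sum_{j=1}^m\phi_j(v_j)+R(u)\quad\mbox{s.t.}\quad g_j(u)=v_j,\ \ j=1,\dots,m,\quad u\in\UU .
\]
Here $R$ may be a nonconvex penalty such as SCAD or MCP. Each oracle call is a pass over the data. The number $m$ of constraints can be very large while $n$ stays moderate.

\subsubsection{Smooth minimization over a cube}
If $J$, $H$ and $\Theta$ vanish and $\UU=[0,1]^n$, the task is to find an approximate KKT point of a smooth function on a cube. This is the problem studied by Vavasis~\cite{Vav}. All our hard instances are of this form.

\subsection{Background and related works}

The method of~\cite{ZZZ} descends from the auxiliary problem principle of Cohen and Zhu~\cite{CZ}. Its complexity $O(\eps^{-2})$ is shared by several nonconvex variants of ADMM, such as~\cite{JLMZ,ZL}. Without the condition on the images, larger powers of $1/\eps$ appear in the known bounds~\cite{LMX}. Carmon {\em et al.}~\cite{CDHS} proved that $\eps^{-2}$ is optimal for smooth minimization when the dimension is unrestricted. Dimension-free lower bounds are also available for affine constraints~\cite{LLX} and for minimax problems~\cite{PZL}.

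Less is known in fixed dimension, even for a smooth function on $[0,1]^n$. Vavasis~\cite{Vav} obtained the upper bound $O(\eps^{-2n/(n+2)})$, and the deterministic lower bound $\Omega(\eps^{-1/2})$ for $n=2$. Bubeck and Mikulincer~\cite{BM} extended the lower bound to randomized methods and matched it for $n=2$, both up to logarithms. They also improved the upper bound to $O(\eps^{-2(n-1)/(n+1)})$. Hollender and Zampetakis~\cite{HZ} removed the logarithm from the planar upper bound. One-dimensional problems are treated in~\cite{CBS}, and parallel methods in~\cite{ZHTS}. We know of no earlier upper bound with exponent below $2(n-1)/(n+1)$ for $n\ge3$, and of no lower bound with exponent above $1$ in any fixed dimension.

The discrete analogue is local search on the grid $\{1,\dots,M\}^n$. Aldous's sampling method~\cite{Ald} solves it with $O(M^{n/2})$ queries, and S.~Zhang~\cite{Zha} proved this optimal for $n\ge4$. Smoothness limits how such lower bounds transfer. A valley of depth $h$ has width of order $\sqrt h$, so a long descending path becomes easy to see.

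Several of our ingredients come from these works. The algorithm combines Aldous's sampling with Vavasis's idea of a coarse grid followed by gradient steps. A valley that descends against a background slope is the basic device of~\cite{Vav,BM}; see also~\cite{FGHS}. Folding a time coordinate into space is related to the clock of~\cite{Zha}. We smooth our functions by the regularization of Lasry and Lions~\cite{LL}. The main new ingredient is a hierarchy of chambers with hidden exits, which keeps the valley thin however deep it goes.

\subsection{Main contributions and outline of the paper}

Let $L$ be the smoothness constant of (P), and let $\UU\subseteq[0,D]^n$. We prove:
\begin{itemize}
\item[(i)] For every $n$, a randomized first-order primal-dual method finds an $\eps$-stationary point of (P) in $O((LD/\eps)^{2n/(n+4)})$ expected oracle calls (Theorem~\ref{thm:upper}).
\item[(ii)] For every $n\ge7$, any method needs $\Omega((LD/\eps)^{2n/(n+4)})$ calls (Theorem~\ref{thm:lower}).
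\end{itemize}
There are no logarithmic factors, and the hidden constants depend only on $n$. The exponents of $1/\eps$ compare as follows.
\begin{center}
\begin{tabular}{l|ccccc}
 & $n=3$ & $n=4$ & $n=7$ & $n=10$ & general $n$\\ \hline
upper bound of \cite{BM} (smooth case) & $1$ & $6/5$ & $3/2$ & $18/11$ & $2(n-1)/(n+1)$\\
upper bound (i) & $6/7$ & $1$ & $14/11$ & $10/7$ & $2n/(n+4)$\\
lower bound (ii) & -- & -- & $14/11$ & $10/7$ & $2n/(n+4)$ for $n\ge7$
\end{tabular}
\end{center}
We do not determine the exponent for $3\le n\le6$, or the exact exponent of deterministic methods. The constant in (i) is of order $n^{O(n)}$, so the method is mainly of theoretical interest.

Section~\ref{sec:pre} fixes the setting. Section~\ref{sec:alg} presents the method and Section~\ref{sec:conv} analyzes it. Section~\ref{sec:hard} constructs a hard function on a long tube. Section~\ref{sec:opt} bounds the progress of any method on this function and folds the tube into a cube.

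\section{Notations and Assumptions}\label{sec:pre}

Norms are Euclidean. We write $\partial$ for the limiting subdifferential~\cite{RW}, and $\mathcal I_\UU$ and $\mathcal N_\UU$ for the indicator and the normal cone of $\UU$. Constants in $O(\cdot)$ and $\asymp$ depend only on $n$.

\begin{assumption}\label{ass}
{\ }
\begin{itemize}
\item[$(H_1)$] $\UU$ is a closed convex subset of $[0,D]^n$. The function $J:\RR^n\to\RR\cup\{+\infty\}$ is lower semicontinuous and finite somewhere on $\UU$.
\item[$(H_2)$] $B$ has full column rank and ${\rm Im}(\Theta)\subseteq{\rm Im}(B)$. We put $v(u)=-B^\dagger\Theta(u)$.
\item[$(H_3)$] $G$, $H$ and $\Theta$ are continuously differentiable, and $\phi(u)=G(u,v(u))+H(v(u))$ has an $L$-Lipschitz gradient on $[0,D]^n$.
\end{itemize}
\end{assumption}

Condition $(H_3)$ holds for some $L$ whenever $\nabla G$, $\nabla H$ and $\nabla\Theta$ are Lipschitz. There are two differences from~\cite{ZZZ}: we bound $\UU$ instead of assuming coercivity, and we linearize all of $\Theta$.

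\begin{definition}[$\eps$-stationarity, as in \cite{ZZZ}]
A triple $(u,v,p)$ with $u\in\UU$ is $\eps$-stationary for (P) if the set
\[
\left(\begin{array}{c}
\nabla_uG(u,v)+\nabla\Theta(u)^\top p+\partial(J+\mathcal I_\UU)(u)\\
\nabla_vG(u,v)+\nabla H(v)+B^\top p\\
\Theta(u)+Bv
\end{array}\right)
\]
contains a vector of norm at most $\eps$.
\end{definition}

Put $F=\phi+J+\mathcal I_\UU$ and $p(u)=-(B^\dagger)^\top[\nabla_vG(u,v(u))+\nabla H(v(u))]$. The chain rule gives
\begin{equation}\label{eq:red}
\nabla\phi(u)=\nabla_uG(u,v(u))+\nabla\Theta(u)^\top p(u).
\end{equation}
Hence $(u,v(u),p(u))$ is $\eps$-stationary whenever $\dist(0,\partial F(u))\le\eps$.

An {\em oracle call} does one of the following. It returns the values and first derivatives of $G$, $H$ and $\Theta$ at a point $(u,v)$ with $u\in[0,D]^n$; or it returns a value of $J$; or it returns a proximal point of $J+\mathcal I_\UU$, selected by a fixed rule. Between calls, a method may perform any computation and use randomness.

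The following standard fact is used in the lower bound.

\begin{proposition}[\cite{LL}; {\cite[Theorem 10.31]{RW}}]\label{prop:LL}
Let $\Psi=\min_\alpha\psi_\alpha$, where each $\psi_\alpha:\RR^n\to\RR$ has a $1$-Lipschitz gradient. Suppose that, near each point, the minimum can be restricted to a compact set of indices on which $\psi_\alpha$ and $\nabla\psi_\alpha$ vary continuously. Define
\[
g(x)=\max_z\ \{\Psi(z)-\|z-x\|^2\}.
\]
Then the maximizer $z(x)$ is unique, and $\nabla g(x)=2(z(x)-x)$ is $2$-Lipschitz. Moreover, $\nabla g(x)$ is a convex combination of the gradients at $z(x)$ of those $\psi_\alpha$ that are {\em active} there, that is, equal to $\Psi$ at $z(x)$.
\end{proposition}

Indeed, $-g$ is a Moreau envelope of the $1$-weakly convex function $-\Psi$.

\section{A Sampling Approach to (P)}\label{sec:alg}

For $z\in[0,D]^n$ and $\rho>0$, the {\em linearized Lagrangian step} is
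\[
\mathcal S_\rho(z)\in\arg\min_{u\in\UU}\ \langle\nabla_uG(z,v(z)),u\rangle+J(u)+\langle p(z),\nabla\Theta(z)u\rangle+\frac\rho2\|u-z\|^2 .
\]
It has the form of the primal step in~\cite{ZZZ}, and it splits over blocks when $J$ and $\UU$ do. It costs $O(1)$ calls, and so does the {\em score}
\[
V(z)=F(\mathcal S_L(z)).
\]

Let $M=\lceil(LD/\eps)^{4/(n+4)}\rceil$ and $Z=\{0,D/M,\dots,D\}^n$. Write $[u]$ for a point of $Z$ nearest to $u$. Then $\|u-[u]\|\le\delta:=\sqrt nD/(2M)$. A point $z'\in Z$ is a {\em successor} of $z\in Z$ if $\|z'-z\|\le3\delta$ or $z'=[\mathcal S_L(z)]$. Each point has $O(1)$ successors.

A {\em descent step} replaces $u$ by $u^+=\mathcal S_{9L}(u)$. If $\|u^+-u\|\le\eps/(10L)$, the whole method stops and returns $(u^+,v(u^+),p(u^+))$.

\medskip
\noindent\rule{\textwidth}{1.2pt}\\
{\bf Sampled Linearized Lagrangian method (SLL)}\\[-6pt]
\noindent\rule{\textwidth}{0.4pt}
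\begin{enumerate}
\item Draw $\lceil|Z|^{1/2}\rceil$ independent uniform points of $Z$. Let $z^0$ be one with the least score, and set $\tau=V(z^0)$.
\item From $\mathcal S_L(z^0)$, take $\lceil50L^2\delta^2/\eps^2\rceil$ descent steps. Call the result $\bar u$.
\item By breadth-first search, find the set $\mathcal C$ of points reachable from $[\bar u]$ along successors, using only points with score less than $\tau$. Let $z^*$ minimize $V$ over $\mathcal C$.
\item From $\mathcal S_L(z^*)$, take descent steps until the method stops.
\end{enumerate}
\vspace{-6pt}
\noindent\rule{\textwidth}{1.2pt}

\begin{remark}
Step 1 makes the set $\{z\in Z:V(z)<\tau\}$ small, so that Step 3 can explore a whole component of it. Step 2 creates a margin below $\tau$, which prevents the final descent from leaving that component.
\end{remark}

\begin{proposition}\label{prop:step}
Let $z\in[0,D]^n$, $u\in\UU$ and $z^+=\mathcal S_\rho(z)$. Then
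\[
F(z^+)+\frac{\rho-L}2\|z^+-z\|^2\le F(u)+\frac{\rho+L}2\|u-z\|^2,
\qquad
\dist(0,\partial F(z^+))\le(\rho+L)\|z^+-z\| .
\]
\end{proposition}
\begin{proof}
By \eqref{eq:red}, $z^+$ minimizes $\langle\nabla\phi(z),\cdot\rangle+J+\mathcal I_\UU+\frac\rho2\|\cdot-z\|^2$. Compare the values at $z^+$ and $u$, and bound the linearization error of $\phi$ at both points. This gives the first inequality. The optimality condition gives $\nabla\phi(z^+)-\nabla\phi(z)-\rho(z^+-z)\in\partial F(z^+)$, and hence the second.
\end{proof}

\section{Convergence of SLL}\label{sec:conv}

\begin{lemma}[grid scores]\label{lem:score}
Let $u\in\UU$ with $F(u)<\infty$, and let $u^+=\mathcal S_{9L}(u)$.
\begin{itemize}
\item[{\rm(i)}] $F(u^+)\le F(u)-4L\|u^+-u\|^2$. In particular, a descent step that does not stop the method lowers $F$ by more than $\eps^2/(25L)$.
\item[{\rm(ii)}] $V([u])\le F(u)+L\delta^2$.
\item[{\rm(iii)}] If $\|u^+-u\|>\delta$, then $V([u])<F(u)$.
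\end{itemize}
\end{lemma}
\begin{proof}
Statements (i) and (ii) are Proposition~\ref{prop:step} with $(\rho,z)=(9L,u)$ and $(L,[u])$. For (iii), let $r=\|u^+-u\|$ and use $u^+$ as the comparison point:
\[
V([u])\le F(u^+)+L(r+\delta)^2\le F(u)-2Lr^2+2L\delta^2 .\qedhere
\]
\end{proof}

\begin{theorem}[upper bound]\label{thm:upper}
Let Assumption~\ref{ass} hold and let $0<\eps\le LD$. Then SLL always returns an $\eps$-stationary point of (P). Its expected number of oracle calls is $O\big((LD/\eps)^{2n/(n+4)}\big)$.
\end{theorem}
\begin{proof}
Any returned point is $\eps$-stationary by Proposition~\ref{prop:step}. Suppose that Step 2 does not stop the method. Then $F(\bar u)<\tau-2L\delta^2$ by Lemma~\ref{lem:score}(i). By (ii), $[\bar u]\in\mathcal C$ and
\[
V^*:=V(z^*)\le V([\bar u])<\tau-L\delta^2 .
\]

Let $u^0,u^1,\dots$ be the iterates of Step 4. They satisfy $F(u^k)\le F(u^0)=V^*$, so $V([u^k])<\tau$ by (ii). We claim that $[u^k]\in\mathcal C$ for all $k$. The point $[u^0]$ is a successor of $z^*$. If $[u^k]\in\mathcal C$, then $V([u^k])\ge V^*\ge F(u^k)$, and (iii) gives $\|u^{k+1}-u^k\|\le\delta$. Thus $[u^{k+1}]$ is a successor of $[u^k]$, which proves the claim. It follows that $F(u^k)\ge V([u^k])-L\delta^2\ge V^*-L\delta^2$. So Step 4 takes at most $25L^2\delta^2/\eps^2+1$ descent steps.

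Order $Z$ by increasing score, and let $N_0$ be the sample size. The $i$-th point has score below $\tau$ only if none of the first $i$ points was drawn. Hence
\[
\EE|\mathcal C|\le\sum_{i=1}^{|Z|}(1-i/|Z|)^{N_0}\le|Z|/(N_0+1)\le|Z|^{1/2}.
\]
The expected total cost is $O(M^{n/2}+(LD/\eps)^2M^{-2})$. The choice of $M$ gives the result.
\end{proof}

\begin{remark}
By Markov's inequality, a budget of $k$ calls yields a residual of $O(LD\,k^{-1/2-2/n})$ with probability at least $9/10$.
\end{remark}

\section{A Hard Instance on a Long Tube}\label{sec:hard}

From now on $n\ge7$. We write $x=(s,y)\in\RR\times\RR^{n-1}$ and call $s$ the {\em time}. The unit vectors of the coordinates $s$ and $y_1$ are $\ee_0$ and $\ee_1$. We fix a large length $\ell$ and work in the slab $\Sigma=\{0\le s\le\ell\}$.

The instance is a valley that descends with slope one along a random curve. It crosses a floor that rises with time, so that off the valley, descent only leads backwards. After a time $t$ the valley would have width $\sqrt t$ and could be followed in long strides. To prevent this, we lower the floor repeatedly, in regions called {\em chambers}. Inside a chamber the valley is shallow and thin again. The valley leaves each chamber through a side wall, at a random place that is as costly to find as the chamber is to traverse. Chambers are nested to a depth of order $\log\log\ell$.

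\subsection{The construction}

Let $\theta=31/40$ and $\kappa=1/10$, and let $\Lambda$ be a large constant that depends only on $n$. Given $\ell>\Lambda$, define $\ell_K=\ell$ and $\ell_{k-1}=\ell_k^\theta$, with $K\ge1$ chosen so that $\Lambda^\theta<\ell_0\le\Lambda$. Put
\[
r_k=3\sqrt{\ell_k},\qquad \eta_k=\frac{2^{-k}+2^{k-K}}{100},\qquad m_k=\eta_k\ell_k,\qquad
M_k=\Big\lfloor\frac{\ell_k-7m_k}{\ell_{k-1}}\Big\rfloor\ \ (k\ge1),\qquad M_0=0,
\]
\[
b_k=6r_{k+1},\quad a_k=r_{k+1}\Big(\frac{r_{k+1}}{\eta_k}\Big)^{\frac1{n-2}}\quad(k<K),\qquad a_K=b_K=r_K^{\frac{n+2}{n-1}} .
\]
Let $\mathcal B_k=[-b_k,b_k]\times[-a_k,a_k]^{n-2}$ and $A_k=b_ka_k^{n-2}$. At level $k$, the number $\ell_k$ will be the length of a chamber and $\mathcal B_k$ its cross-section. The number $r_k$ bounds the radius of the valley on its floor, and $m_k$ is a margin of time.

\begin{lemma}[parameters]\label{lem:par}
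If $\Lambda$ is large enough, then for $0\le k<K$:
\begin{itemize}
\item[{\rm(i)}] $b_k\le a_k$,\quad $16a_k\le b_{k+1}$,\quad and\quad $10n\,a_{k+1}\le m_k\le m_{k+1}/2$;
\item[{\rm(ii)}] $r_{k+1}^{n-1}/(m_ka_k^{n-2})=1/\ell_k$\quad and\quad $A_k/A_{k+1}=O(1/\ell_{k+1})$;
\item[{\rm(iii)}] $N:=M_1\cdots M_K\ge\ell/(2\Lambda)$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $\ell_k\ge\ell_0^{1+k/4}$ and $1/\eta_k\le100\cdot2^k$. So, for large $\Lambda$, any fixed power of $1/\eta_k$ is negligible against any fixed positive power of $\ell_k$. Also $\eta_{k+1}/\eta_k\in[\frac12,2]$ and $\eta_{K-1}\ge1/200$.

(i). It suffices to compare exponents. Up to negligible factors, $m_k$ is $\ell_k$, $b_k$ is $\ell_{k+1}^{1/2}$, and $a_k$ is $\ell_{k+1}^\alpha$ with $\alpha=\frac{n-1}{2(n-2)}\in(\frac12,\frac35]$. If $k+1<K$, the inequalities follow from $\alpha<1/(2\theta)$ and $\alpha<\theta^2$. If $k+1=K$, they follow from $\alpha<\frac{n+2}{2(n-1)}\le\frac34<\theta$.

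(ii). The identity is the definition of $a_k$. We have $A_k=6r_{k+1}^n/\eta_k$ for $k<K$, and $A_K=r_K^{n+2}$. This settles $k=K-1$. For smaller $k$ we get $A_k/A_{k+1}\le2\ell_{k+1}^{-9n/62}$, and $9n>62$.

(iii). Use $M_k\ell_{k-1}/\ell_k\ge1-7\eta_k-\ell_k^{\theta-1}$, together with $\sum_k7\eta_k\le0.28$ and $\sum_k\ell_k^{\theta-1}\le0.1$.
\end{proof}

We enlarge $\Lambda$ without comment whenever an estimate needs $\ell_0$ to be large.

\paragraph{Chambers.} Chambers form a rooted tree with levels $K,\dots,0$. A chamber $T$ of level $k$ has an {\em apex} $(s_T,p_T)$ and occupies the times $[s_T,s_T+\ell_k]$. The root has level $K$ and apex $(0,0)$. The chamber $T$ has $M_k+1$ {\em stations} $q^1,\dots,q^{M_k+1}\in\RR^{n-1}$, with
\[
q^i-p_T\ \mbox{ uniform in }\ \big((-1)^i[b_k/8,b_k/4]\big)\times[-a_k/4,a_k/4]^{n-2}.
\]
For $i\le M_k$, the $i$-th child of $T$ has level $k-1$ and apex $(s_T+3m_k+(i-1)\ell_{k-1},\,q^i)$. The last station is the {\em exit station}. Each chamber other than the root also has an {\em exit time} $\tau_T$, uniform in $s_T+[\ell_k-3m_k,\ell_k-2m_k]$. All offsets $q^i-p_T$ and all exit times are independent. There are $N$ leaves.

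The {\em body} of the root is $\RR^n$. The body of any other chamber is the convex set
\[
S_T=\{(s,y):\ \|y-p_T\|\le s-s_T\le\ell_k,\ \ y-p_T\in\mathcal B_k\}.
\]
The {\em core} of $T$ is $\{(s,y):\ m_k\le s-s_T\le\ell_k-m_k,\ y-p_T\in\frac12\mathcal B_k\}$.

\paragraph{The curve.} Let $\gamma(\sigma)=(\sigma,c(\sigma))$, where $c$ starts at $0$ and is constant except during {\em links}. A link moves $c$ to a target by changing $y_1,\dots,y_{n-1}$ one after another, each at speed $\kappa$. These $n-1$ straight parts are its {\em legs}. There are two kinds of links.
\begin{itemize}
\item The {\em entry link} of $T$ starts at time $s_T+2m_k$. It goes from $p_T$ to the first station of $T$.
\item If $T$ is the $i$-th child of $T'$, its {\em exit link} starts at time $\tau_T$. It goes from the exit station of $T$ to station $i+1$ of $T'$.
\end{itemize}
The valley will end at time $s_\star=\ell-3m_K$.

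\begin{lemma}[geometry]\label{lem:geo}
Links do not overlap in time, so $c$ is well defined and $\kappa$-Lipschitz. Let $T$ have level $k<K$, and let $r=r_{k+1}$.
\begin{itemize}
\item[{\rm(i)}] $c=p_T$ on $[s_T-m_k,\,s_T+2m_k]$.
\item[{\rm(ii)}] The core of $T$ contains $\gamma([s_T+m_k,\tau_T])$ and the bodies of all descendants of $T$. The $3r$-neighborhood of the core lies in $S_T$. Likewise, the core of the root contains $\gamma([m_K,s_\star])$ and all other bodies.
\item[{\rm(iii)}] The exit link of $T$ ends by time $s_T+\ell_k-m_k$. From the end of its first leg until time $s_T+\ell_k+2m_k$, the curve stays at distance more than $3r$ from $S_T$.
\item[{\rm(iv)}] The bodies of $T$ and of any sibling of $T$ are more than $3r$ apart.
\end{itemize}
\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:par}(i) throughout. In the exit link of a level-$k$ chamber, each coordinate changes by at most $a_{k+1}$. So this link lasts at most $10na_{k+1}\le m_k$. An entry link lasts at most $m_{k-1}\le m_k/2$ if $k\ge1$, and at most $m_0$ if $k=0$. The children of $T$ occupy times in $s_T+[3m_k,\ell_k-4m_k]$. These facts give the first assertion, (i), and the first part of (iii).

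Stations lie in $p_T+\frac14\mathcal B_k$, and $\mathcal B_{k-1}\subseteq\frac14\mathcal B_k$. During a link, each coordinate stays between its initial and final values. The inclusions in the core follow by induction on $k$. The neighborhood of the core lies in $S_T$ because $3r=b_k/2\le a_k/2$ and $m_k-3r\ge\sqrt n\,a_k$.

Finally, consecutive stations of the parent of $T$ differ by at least $b_{k+1}/4\ge4b_k$ in the coordinate $y_1$. After the first leg, this coordinate does not change until time $s_T+\ell_k+2m_k$. This gives the rest of (iii), and it gives (iv) for consecutive siblings. Other siblings are at least $\ell_k$ apart in time.
\end{proof}

\paragraph{The function.} The {\em pieces} are the functions
\begin{align*}
\psi_\sigma(x)&=-\sigma+\tfrac12\|x-\gamma(\sigma)\|^2 &&(\sigma\le s_\star),\\
\psi_T(x)&=\ell_k+s-2s_T+\tfrac12\dist^2(x,S_T) &&(T\mbox{ of level }k).
\end{align*}
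We call them {\em valley pieces} and {\em chamber pieces}. Their {\em supports} are $\{\gamma(\sigma)\}$ and $S_T$. The {\em height} of a piece $\psi$ at $x$ is $\psi(x)+s$. If $\Delta$ is the distance from $x$ to the support, then
\begin{equation}\label{eq:height}
\psi_\sigma(x)+s\ge\tfrac12\Delta^2-2\Delta,\qquad
\psi_T(x)+s\ge\ell_k+\tfrac12\Delta^2-2\Delta\quad(T\ne\mbox{root}).
\end{equation}
On $S_T\cap\Sigma$, the height of $\psi_T$ lies in $[\ell_k,3\ell_k]$ and its gradient is $\ee_0$.

Order the leaves by time. If $T$ is the $j$-th leaf, put $t_j=s_T+2m_0$; then $t_{j+1}-t_j\ge\ell_0$. Let $\mathcal P_j$ consist of the $\psi_\sigma$ with $\sigma\le t_j$ and the $\psi_T$ with $s_T\le t_j$. Let $\mathcal P_{N+1}$ consist of all pieces. Proposition~\ref{prop:LL} applies to $\Psi_j=\min_{\psi\in\mathcal P_j}\psi$, and yields a function $g_j$ with maximizer $z_j(x)$. The hard function is
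\[
g=g_{N+1}.
\]
The {\em progress} of a point $x$ is
\[
\pi(x)=\min\{j:\ g_j(x)=g(x)\}.
\]
The functions $g_1\ge g_2\ge\dots\ge g$ are differentiable. So for $j\ge\pi(x)$, the functions $g_j$ and $g$ have the same value and the same gradient at $x$.

\subsection{Stationary points of $g$}

\begin{lemma}[locality]\label{lem:loc}
Let $T$ have level $k$, let $\psi_T\in\mathcal P_j$, and let $x\in S_T\cap\Sigma$ and $z=z_j(x)$. Then $\|z-x\|\le r_k$. Every piece whose support is farther than $3r_k$ from $x$ is strictly larger than $\psi_T$ at $z$. Consequently, $\pi(x)\le j$ if $\mathcal P_j$ contains all pieces whose supports come within $3r_k$ of $x$.
\end{lemma}
\begin{proof}
Let $\rho=\|z-x\|$. Then
\[
\Psi_j(x)\le\Psi_j(z)-\rho^2\le\psi_T(z)-\rho^2\le\psi_T(x)+\rho-\rho^2/2 .
\]
All heights at $x$ are at least $-2$, and that of $\psi_T$ is at most $3\ell_k$. Hence $\rho^2/2-\rho\le3\ell_k+2$, and so $\rho\le r_k$.

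The height of $\psi_T$ at $z$ is then at most $3\ell_k+2r_k+r_k^2/2\le8\ell_k$. By \eqref{eq:height}, a piece supported farther than $2r_k$ from $z$ has height more than $8\ell_k$ there. Under the last hypothesis we therefore have $\Psi_{N+1}(z)=\Psi_j(z)$. This gives $g(x)\ge g_j(x)$, and equality follows.
\end{proof}

\begin{proposition}[no early stationary points]\label{prop:nostat}
If $x\in\Sigma$ and $\|\nabla g(x)\|<1/4$, then $\pi(x)=N+1$.
\end{proposition}
\begin{proof}
Let $\zeta=\nabla g(x)$ and $z=z_{N+1}(x)=(s,y)$. In this proof, $s$ and $y$ are the coordinates of $z$, and ``active'' refers to $z$. By Lemma~\ref{lem:loc}, $s\ge-r_K$.

Suppose first that $\psi_{s_\star}$ is active. Then $\|x-\gamma(s_\star)\|\le3r_K$ by Lemma~\ref{lem:loc}. All pieces of $\mathcal P_N$, except that of the root, are supported at times at most $\ell-4m_K$, and $m_K>6r_K$. The same lemma gives $\nabla g_N(x)=\ee_0\ne\zeta$, so $\pi(x)=N+1$.

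Assume now that $\psi_{s_\star}$ is not active. We show that $\|\zeta\|\ge1/4$.

\smallskip
{\bf Step 1: chamber pieces.} Let $\psi_T$ be active, where $T$ has level $k<K$ and parent $T'$. Put $r=r_{k+1}$ and $\Delta=\dist(z,S_T)$. The $r$-neighborhood of $S_T$ lies in $S_{T'}\cap\Sigma$. If $\Delta>r$, then $\dist(z,S_{T'})\le\Delta-r$, and so
\[
\psi_T(z)-\psi_{T'}(z)\ge r^2/2-3\ell_{k+1}>0 .
\]
This contradicts activity. Hence
\begin{equation}\label{eq:act}
\dist(z,S_T)\le r,\qquad z\in S_{T'}\cap\Sigma,\qquad\mbox{and all active pieces have height at most }3\ell_{k+1}.
\end{equation}
In particular, $z$ lies in the body of every ancestor of $T$. By Lemma~\ref{lem:geo}(iv), any two chambers with active pieces lie on one branch of the tree. So at most one of them has $z\notin S_T$. Proposition~\ref{prop:LL} now gives
\begin{equation}\label{eq:zeta}
\zeta=(1-\lambda)\ee_0+\nu+\lambda\xi .
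\end{equation}
Here $\lambda\in[0,1]$ is the total weight of the valley pieces, and $\xi$ is a convex combination of their gradients $z-\gamma(\sigma)$. The vector $\nu$ is either zero or a positive multiple of $z-z'$, where $z'$ is the projection of $z$ onto the one exceptional body $S_T$.

The point $z'$ is not the apex of $T$. Otherwise Lemma~\ref{lem:geo}(i) would give $\psi_T(z)-\psi_{s_T-1}(z)=\ell_k-3/2>0$. Write $z'-(s_T,p_T)=(s',y')$, so that $s'>0$ and $\|y'\|\le s'$. The projection inequality gives $\nu_ss'+\langle\nu_y,y'\rangle\ge0$. Hence $\nu_s\ge-\|\nu_y\|$, and therefore
\begin{equation}\label{eq:floor}
\|(1-\lambda)\ee_0+\nu\|\ge(1-\lambda)/\sqrt2 .
\end{equation}
This settles the case $\lambda=0$.

\smallskip
{\bf Step 2: valley pieces.} Let $\bar y=y-c(s)$ and $\omega=(-1,\bar y)$. Let $\psi_\sigma$ be active, and put $\xi'=z-\gamma(\sigma)$. The index $\sigma<s_\star$ minimizes $\psi_\sigma(z)$, so the one-sided derivatives in $\sigma$ give $|1+\xi'_s|\le\kappa\|\xi'_y\|$. Also $\|\xi'_y-\bar y\|\le\kappa|\xi'_s|$. Hence $\|\xi'-\omega\|\le\sqrt2\kappa\|\xi'\|$, which implies $\|\xi'-\omega\|\le\|\omega\|/6$. By convexity,
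\begin{equation}\label{eq:xi}
\|\xi-\omega\|\le\|\omega\|/6 .
\end{equation}
This settles the case $\lambda=1$, since then $\nu=0$ and $\|\zeta\|\ge5/6$.

Now let $0<\lambda<1$. Some chamber piece is active, so the common height of the active pieces is at least $\ell_0-2$. This height equals $\xi'_s+\frac12\|\xi'\|^2$. As $\ell_0$ is large, we get $\|\omega\|\ge100$ and $\|\xi\|\ge80$.

\smallskip
{\bf Step 3: where the valley meets a wall.} We claim that one of the following holds.
\begin{itemize}
\item[(A)] $\langle\nu_y,\bar y\rangle\ge0$.
\item[(B)] For some $\iota\in\{\pm\ee_1\}$, we have $\nu=\|\nu\|\iota$ and $\langle\xi,\ee_0+\kappa\iota\rangle=-1$.
\end{itemize}
This is clear if $\nu=0$. Otherwise let $T$ be the exceptional chamber and $r=r_{k+1}$. By \eqref{eq:height} and \eqref{eq:act}, every active $\psi_\sigma$ has $\|z-\gamma(\sigma)\|\le r$. So $\gamma(\sigma)$ is within $2r$ of $S_T$. It is not in the core of $T$, because $z\notin S_T$. By Lemma~\ref{lem:geo}(ii) and (iii), either $\sigma\in[s_T-2r,s_T+m_k]$, or $\sigma$ is interior to the first leg of the exit link of $T$. These two ranges are more than $2r$ apart, so all active $\sigma$ lie in the same one.

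In the first range, $c(s)=p_T$ by Lemma~\ref{lem:geo}(i). The function $\dist^2((s,\cdot),S_T)$ is convex and symmetric about $p_T$. Hence (A) holds.

In the second range, let the leg have direction $\ee_0+\kappa\iota$. The leg starts in $p_T+\frac14\mathcal B_k$, and only $y_1$ changes along it. It runs between the times $s_T+\ell_k-3m_k$ and $s_T+\ell_k-m_k$. So $z$ is projected onto $S_T$ by clipping $y_1$, on the side to which $\iota$ points. Thus $\nu=\|\nu\|\iota$. Stationarity of $\psi_\sigma(z)$ in $\sigma$ gives $\langle z-\gamma(\sigma),\ee_0+\kappa\iota\rangle=-1$ for every active $\sigma$. Hence (B) holds.

\smallskip
{\bf Step 4: the estimate.} In case (A), \eqref{eq:zeta} and \eqref{eq:xi} give
\[
\|\zeta\|\ge\langle\zeta_y,\bar y\rangle/\|\bar y\|\ge\lambda(\|\bar y\|-\|\omega\|/6)\ge0.8\,\lambda\|\omega\| .
\]
So $\lambda\le\|\zeta\|/80$ and $\lambda\|\xi\|\le1.5\|\zeta\|$. By \eqref{eq:floor}, $(1-\lambda)/\sqrt2\le2.5\|\zeta\|$. It follows that $\|\zeta\|\ge1/4$.

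In case (B), take the inner product of \eqref{eq:zeta} with $\ee_0+\kappa\iota$. This gives $1+\kappa\|\nu\|\le2\lambda+2\|\zeta\|$. Therefore
\[
80\lambda\le\lambda\|\xi\|\le\|\zeta\|+1+\|\nu\|\le21\|\zeta\|+20\lambda .
\]
So $\lambda\le0.35\|\zeta\|$, and $1\le2\lambda+2\|\zeta\|\le2.7\|\zeta\|$.
\end{proof}

\begin{lemma}[behavior near the boundary]\label{lem:bdry}
On $\Sigma$ we have $|g|\le3\ell$ and $\|\nabla g\|\le2r_K$. Moreover:
\begin{itemize}
\item[{\rm(i)}] $g=s+\ell+\frac14$ if $\|y\|\ge\sqrt n\,a_K$ or $s\ge\ell-2m_K$;
\item[{\rm(ii)}] if $s\le m_K$, then $\nabla_yg$ is a nonnegative multiple of $y$, and $\nabla g=-\ee_0$ when $y=0$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $-s-2\le g\le s+\ell+\frac14$. Apply Lemma~\ref{lem:loc} to the root, and let $z=z_{N+1}(x)$. The gradient bound follows. In (i), only the root piece $s+\ell$ is active at $z$.

In (ii), the only other active pieces come from the straight part $c=0$ of the curve. They have gradient $(-1,z_y)$ at $z$. So $\nabla g=(1-\lambda)\ee_0+\lambda(-1,z_y)$, where $z_y=y+\frac\lambda2z_y$. If $y=0$, then $z_y=0$. The valley then has negative height at $z$, which forces $\lambda=1$.
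\end{proof}

\section{Optimality of the Rate}\label{sec:opt}

\subsection{The progress of a method}

Let $\mathcal F_j$ be the $\sigma$-field generated by the exit times before $t_j$ and by the offsets of those stations towards which a link starts before $t_j$. Which variables these are does not depend on the outcome. They determine $\mathcal P_j$, and all other variables are independent of them.

\begin{lemma}[one query]\label{lem:one}
For all $j\le N$ and $x\in\Sigma$, we have $\EE[(\pi(x)-j)_+\mid\mathcal F_j]=O(1)$.
\end{lemma}
\begin{proof}
Let $T_0,\dots,T_K$ be the $j$-th leaf and its ancestors. Let $k$ be the least index with $x\in S_{T_k}$; it is determined by $\mathcal F_j$. Call a set {\em near} if it comes within $3r_k$ of $x$. By Lemma~\ref{lem:loc}, $\pi(x)\le j$ unless some piece outside $\mathcal P_j$ has a near support. The same lemma shows that always
\begin{equation}\label{eq:gain}
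(\pi(x)-j)_+\le1+(s+3r_k-t_j)_+/\ell_0=O(\ell_k).
\end{equation}
This settles the case $k=0$, since $\ell_0\le\Lambda$.

Let $k\ge1$. As $x\notin S_{T_{k-1}}$, the core of $T_{k-1}$ is not near. By Lemma~\ref{lem:geo}, a near support of a piece outside $\mathcal P_j$ lies in one of the following sets:
\begin{itemize}
\item[(a)] the exit link of $T_{k-1}$;
\item[(b)] the first leg of the exit link of $T_k$, if $k<K$;
\item[(c)] the exit link of a later child of $T_k$;
\item[(d)] the body of a later child of $T_k$, or a part of the curve that rests at a later station of $T_k$.
\end{itemize}
The children occupy prescribed time intervals of length $\ell_{k-1}>r_k$. So only $O(1)$ children and stations, determined by $s$, can occur in (c) and (d). All probabilities below are conditional on $\mathcal F_j$.

Consider one leg of the exit link of a chamber of level $i$. Given the stations, the leg is a fixed segment translated in time by the exit time. Its moving coordinate has speed $\kappa$. So, given the stations, it is near with probability $O(r_k/m_i)$. In addition, it can be near only if each of its $n-2$ resting coordinates is within $3r_k$ of the corresponding coordinate of $x$. The resting coordinates that precede the moving one belong to the target station. Those that follow it belong to the exit station.

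In (a), neither station is determined by $\mathcal F_j$. The resting coordinates are independent, and each is uniform on an interval of length at least $a_{k-1}/2$; here we use $b_k/8\ge a_{k-1}$. By Lemma~\ref{lem:par}(ii), the link is near with probability
\[
O\big(r_k^{n-1}/(m_{k-1}a_{k-1}^{n-2})\big)=O(1/\ell_{k-1}).
\]
This link lies in the time interval of $T_{k-1}$. If it is near, the middle term of \eqref{eq:gain} is therefore $O(\ell_{k-1})$. So (a) contributes $O(1)$ to the expectation.

In (b), the same argument gives the probability $O(r_k^{n-1}/(m_ka_k^{n-2}))=O(1/\ell_k)$.

In (c), condition also on the offset of the exit station of the child. Each resting coordinate is then distributed like a coordinate of a station of $T_k$, up to a shift. Since $m_{k-1}\ge a_k\ge b_k$, the link is near with probability $O(r_k^{n-1}/A_k)=O(A_{k-1}/A_k)$.

In (d), the station has density $O(1/A_k)$, and it must fall in $y+2\mathcal B_{k-1}$. The probability is again $O(A_{k-1}/A_k)$.

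By Lemma~\ref{lem:par}(ii), the cases (b), (c) and (d) have total probability $O(1/\ell_k)$. By \eqref{eq:gain}, they contribute $O(1)$.
\end{proof}

\begin{proposition}[many queries]\label{prop:many}
There is $c>0$, depending only on $n$, with the following property for all large $\ell$. Let a method query $g$ and $\nabla g$ at no more than $c\,\ell$ points of $\Sigma$. Then the probability that some queried point has $\|\nabla g\|<1/4$ is at most $1/10$.
\end{proposition}
\begin{proof}
We condition on the randomness of the method, so that it becomes deterministic. Let $x_1,x_2,\dots$ be its queries. Fix a large integer $A$, and let $\mathcal J=\{1,1+A,1+2A,\dots\}$. Define a clock by $j_1=1$ and
\[
j_{i+1}=\min\{j\in\mathcal J:\ j>j_i,\ j\ge\pi(x_i)\}.
\]
Then $j_{i+1}-j_i\le A+(\pi(x_i)-j_i)_+$.

For $j\in\mathcal J$ with $j\le N$, run the method on $g_j$ instead of $g$. In this run, compute the clock with $\min\{j':g_{j'}(x)=g_j(x)\}$ in place of $\pi(x)$. Let $X_j$ be the query made when this clock shows $j$, and let $X_j=0$ if it never does. The point $X_j$ is $\mathcal F_j$-measurable.

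Suppose that $j_i=j$ in the true run. Then all earlier queries have progress at most $j$. So the two runs have received the same answers and have shown the same clock values. Hence $x_i=X_j$.

Let $Y$ be the sum of $(\pi(X_j)-j)_+$ over all $j\in\mathcal J$ with $j\le N$. By Lemma~\ref{lem:one}, $\EE Y=O(N/A+1)$. We choose $A$, depending only on $n$, so that $\EE Y\le N/20$ for large $\ell$.

Suppose that one of the first $N/(2A)$ queries has $\|\nabla g\|<1/4$. By Proposition~\ref{prop:nostat}, the clock then passes $N$ within that many steps. Summing its increments up to that moment gives $N\le N/2+Y$. By Markov's inequality, this has probability at most $1/10$. Finally, $N\ge\ell/(2\Lambda)$.
\end{proof}

\subsection{Folding the tube into a cube}

Put $\varrho=2\sqrt n\,a_K$. The function $g$ is affine outside a tube of length $\ell$ and radius $\varrho/2$. This tube has volume $\asymp\ell\varrho^{n-1}\asymp\ell^{(n+4)/2}$. We now pack it into a cube of comparable volume without creating stationary points. Let $e=(1,\dots,1)/\sqrt n$ and $h(x)=\langle e,x\rangle$.

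\begin{lemma}[a rising coil]\label{lem:coil}
For large $\ell$ there are a cube $Q=[0,R]^n$ with $R\asymp\ell^{(n+4)/(2n)}$ and a smooth unit-speed curve $\beta:[0,\ell]\to Q$ such that:
\begin{itemize}
\item[{\rm(i)}] $\beta(s)=se$ for $s\le2\sqrt n\varrho$, and $\dist(\beta(s),\partial Q)\ge2\varrho$ for larger $s$;
\item[{\rm(ii)}] $\langle\beta',e\rangle\ge R/(200\ell)$;
\item[{\rm(iii)}] $\|\beta''\|\le1/(2\varrho)$ and $\|\beta'''\|=O(\varrho^{-2})$, and the normal discs of radius $\varrho$ are pairwise disjoint.
\end{itemize}
\end{lemma}
\begin{proof}
Take a cubic lattice with one axis along $e$ and mesh $\Delta=C_0\varrho$, where $C_0$ is a large constant. Let $m=\lceil(2\ell/\Delta)^{1/n}\rceil$ and $R=20\sqrt n\,m\Delta$. Then $R$ has the stated order, and $\sqrt\ell\ll\varrho\ll R\ll\ell$.

Consider a lattice path that first climbs along $e$, from $0$ to the lattice point nearest to the center of $Q$. It then visits every point of a block of $m^n$ lattice points once, layer by layer. The path has length at least $2\ell$, and $h$ never decreases along it. Parametrize it by arclength $t$, and extend it linearly at both ends. Convolve it with a fixed even smooth kernel, scaled to be supported in $[-\Delta/10,\Delta/10]$.

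The smoothed path has speed in $[1/\sqrt2,1]$, and its second and third derivatives are $O(1/\Delta)$ and $O(1/\Delta^2)$. Its points at parameters $t$ and $t'$ are at least $c_0\min\{|t-t'|,\Delta\}$ apart, with $c_0>0$ absolute. Now add the term $\frac{Rt}{100\ell}\,e$. This can only increase distances, because $h$ was already nondecreasing. For $t\le2\ell$ it moves points by at most $R/50$. Reparametrize by arclength and stop at length $\ell$.

Statements (i) and (ii) follow, and so do the derivative bounds when $C_0$ is large. Suppose that the normal discs at $s\ne s'$ meet at $x$. The distance bound gives $|s-s'|=O(\varrho)$, with a constant independent of $C_0$. For large $C_0$, the function $\|x-\beta(\cdot)\|^2$ is strictly convex between $s$ and $s'$. It cannot be stationary at both points, so the discs are disjoint.
\end{proof}

\begin{proposition}[folding]\label{prop:fold}
For large $\ell$ there is a function $f$ on $Q$ with an $O(1)$-Lipschitz gradient and the following properties. A query to $(f,\nabla f)$ can be answered with at most one query to $(g,\nabla g)$ in $\Sigma$. If
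\[
\dist(0,\nabla f(x)+\mathcal N_Q(x))<1/(9\sqrt n),
\]
then answering the query $x$ involves a point at which $\|\nabla g\|<1/4$.
\end{proposition}
\begin{proof}
Let $\nu_1,\dots,\nu_{n-1}$ be a parallel orthonormal frame normal to $\beta$, so that $\nu_i'=-\langle\beta'',\nu_i\rangle\beta'$. Define
\[
\Gamma(s,y)=\beta(s)+\sum_iy_i\nu_i(s),\qquad 0\le s\le\ell,\quad\|y\|\le\varrho .
\]
By Lemma~\ref{lem:coil}, $\Gamma$ is injective, and $\partial_s\Gamma$ is $\beta'$ times a factor in $[\frac12,\frac32]$. So the singular values of $\nabla\Gamma$ lie in $[\frac12,\frac32]$. The second derivatives of $\Gamma$ are $O(1/\varrho)$. The disc $s=0$ meets $Q$ only at the origin.

Put $\mu=400\ell/R$. Then $\partial_s(\mu h\circ\Gamma)\ge1$. Let $\chi(s,y)=\chi_1(s)\chi_2(\|y\|)$ with smooth nonincreasing cutoffs. The factor $\chi_1$ falls from $1$ to $0$ on $[\ell-2m_K,\ell-m_K]$, and $\chi_2$ falls from $1$ to $0$ on $[\varrho/2,3\varrho/4]$. Define $f=\mu h$ outside the image of $\Gamma$, and inside it define
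\[
f\circ\Gamma=\chi\,(g-3\ell)+(1-\chi)\,\mu h\circ\Gamma .
\]
One query to $g$ evaluates $f$ and $\nabla f$.

{\em Smoothness.} The functions $g-3\ell$ and $\mu h\circ\Gamma$ are $O(\ell)$, hence $O(\varrho^2)$. Their gradients are $O(\varrho)$ and are $O(1)$-Lipschitz, locally. The first and second derivatives of $\chi$ are $O(1/\varrho)$ and $O(1/\varrho^2)$. So $\nabla(f\circ\Gamma)$ is $O(\varrho)$ and locally $O(1)$-Lipschitz. By the bounds on $\Gamma$, the gradient $\nabla f$ is locally $O(1)$-Lipschitz. As $Q$ is convex, the same constant holds on all of $Q$.

{\em Points outside the tube.} Here $x\ne0$ and $\nabla f=\mu e$ with $\mu\ge1$. The feasible direction $-x/\|x\|$ has slope at most $-1/\sqrt n$, so the residual is at least $1/\sqrt n$.

{\em Points inside the tube.} Where $\chi<1$, Lemma~\ref{lem:bdry}(i) gives $\partial_sg=1$. Also $g-3\ell\le0\le\mu h\circ\Gamma$. Hence
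\[
\partial_s(f\circ\Gamma)=\chi+(1-\chi)\,\partial_s(\mu h\circ\Gamma)+\partial_s\chi\,(g-3\ell-\mu h\circ\Gamma)\ge1 .
\]
Where $\chi=1$, we have $\nabla(f\circ\Gamma)=\nabla g$. So $\|\nabla f\|\ge1/6$ in the tube, except at the images of points with $\|\nabla g\|<1/4$. This proves the claim in the interior of $Q$.

It remains to consider a point $x\in\partial Q$ of the tube at which $\|\nabla f\|\ge1/6$. By Lemma~\ref{lem:coil}(i), it lies in the straight initial part. Thus $x=se+x^\perp$ with $x^\perp\perp e$ and $s\le m_K$. By Lemma~\ref{lem:bdry}(ii) and the monotonicity of $\chi_2$,
\[
\nabla f(x)=\alpha e+\alpha'x^\perp\quad\mbox{with }\alpha'\ge0,
\]
and $\alpha=-1$ if $x=0$. At least one of $-\alpha$, $\alpha'\|x^\perp\|$ and $\alpha$ is at least $1/9$. In these three cases we use the feasible directions $e$, $-x^\perp$ and $-x$, respectively. After normalization, the chosen direction has slope at most $-1/(9\sqrt n)$. So the residual is at least $1/(9\sqrt n)$.
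\end{proof}

\subsection{The lower bound}

\begin{theorem}[lower bound]\label{thm:lower}
Let $n\ge7$. There are $c_n,\eps_n>0$ with the following property. For all $L,D>0$ and $0<\eps\le\eps_nLD$, there is a random instance of (P) that satisfies Assumption~\ref{ass}, on which every randomized method making at most
\[
c_n\,(LD/\eps)^{2n/(n+4)}
\]
oracle calls returns an $\eps$-stationary point with probability at most $1/10$. The instance has $\UU=[0,D]^n$, $J=0$, $H=0$, $\Theta=0$ and $B=1$, and $G$ depends only on $u$.
\end{theorem}
\begin{proof}
Let $L_n$ be the Lipschitz constant of $\nabla f$ in Proposition~\ref{prop:fold}. Put
\[
G(u,v)=\phi(u)=\frac{LD^2}{L_nR^2}\,f(Ru/D).
\]
Then $\nabla\phi$ is $L$-Lipschitz on $\UU$. If $(u,v,p)$ is $\eps$-stationary, then $x=Ru/D$ satisfies
\[
\dist(0,\nabla f(x)+\mathcal N_Q(x))\le L_nR\,\eps/(LD).
\]
Recall that $R\asymp\ell^{(n+4)/(2n)}$. So we can choose $\ell\asymp(LD/\eps)^{2n/(n+4)}$ such that the right side is below $1/(9\sqrt n)$. This $\ell$ is large when $\eps_n$ is small.

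Calls to $J$ and to its proximal mapping carry no information. Count the output as one more query. By Proposition~\ref{prop:fold}, a successful method for (P) yields a method that queries $g$ at a point with $\|\nabla g\|<1/4$. Proposition~\ref{prop:many} completes the proof.
\end{proof}

\begin{corollary}[the optimal rate]
For every fixed $n\ge7$, the randomized oracle complexity of finding an $\eps$-stationary point of (P) is of exact order $(LD/\eps)^{2n/(n+4)}$. The same holds for smooth minimization over $[0,D]^n$. Equivalently, the best residual that can be guaranteed with $k$ calls, with probability $9/10$, is of exact order
\[
LD\,k^{-\frac12-\frac2n}.
\]
In particular, no bound of the form $C(n)\,\eps^{-c}$ with $c<2$ can hold in all dimensions, whatever the function $C$.
\end{corollary}
\begin{proof}
Combine Theorems~\ref{thm:upper} and~\ref{thm:lower}, and note that $2n/(n+4)\to2$.
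\end{proof}

\begin{remark}
The difficulty can be placed entirely in one nonlinear constraint. Take $G=0$, $H(v)=v$, $\Theta=\phi$ and $B=-1$. An $\eps$-stationary triple has $|p-1|\le\eps$. For $\eps\le1/2$, its component $u$ is then $2\eps$-stationary for $\phi$ on the cube.
\end{remark}

\begin{remark}
For $n\ge7$, Theorem~\ref{thm:lower} and~\cite{BM} place the deterministic exponent for smooth problems between $2n/(n+4)$ and $2(n-1)/(n+1)$. Its exact value remains open. The restriction $n\ge7$ comes from Lemma~\ref{lem:par}, whose proof needs a number $\theta$ with $\frac{n-1}{2(n-2)}<\theta^2$ and $\theta\le\frac n{n+2}$. We do not know whether Theorem~\ref{thm:upper} is sharp for $3\le n\le6$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Ald} D.~Aldous, Minimization algorithms and random walk on the $d$-cube, {\em Ann. Probab.} 11 (1983), 403--413.
\bibitem{BM} S.~Bubeck and D.~Mikulincer, How to trap a gradient flow, {\em Conference on Learning Theory}, 2020.
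\bibitem{CDHS} Y.~Carmon, J.~C.~Duchi, O.~Hinder and A.~Sidford, Lower bounds for finding stationary points I, {\em Math. Program.} 184 (2020), 71--120.
\bibitem{CBS} S.~Chewi, S.~Bubeck and A.~Salim, On the complexity of finding stationary points of smooth functions in one dimension, {\em Algorithmic Learning Theory}, 2023.
\bibitem{CZ} G.~Cohen and D.~L.~Zhu, Decomposition coordination methods in large scale optimization problems: the nondifferentiable case and the use of augmented Lagrangians, {\em Advances in Large Scale Systems} 1 (1984), 203--266.
\bibitem{FGHS} J.~Fearnley, P.~Goldberg, A.~Hollender and R.~Savani, The complexity of gradient descent: CLS $=$ PPAD $\cap$ PLS, {\em J. ACM} 70 (2022).
\bibitem{HZ} A.~Hollender and M.~Zampetakis, The computational complexity of finding stationary points in non-convex optimization, {\em Conference on Learning Theory}, 2023.
\bibitem{JLMZ} B.~Jiang, T.~Lin, S.~Ma and S.~Zhang, Structured nonconvex and nonsmooth optimization: algorithms and iteration complexity analysis, {\em Comput. Optim. Appl.} 72 (2019), 115--157.
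\bibitem{LL} J.-M.~Lasry and P.-L.~Lions, A remark on regularization in Hilbert spaces, {\em Israel J. Math.} 55 (1986), 257--266.
\bibitem{LMX} Q.~Lin, R.~Ma and Y.~Xu, Inexact proximal-point penalty methods for constrained non-convex optimization, arXiv:1908.11518.
\bibitem{LLX} W.~Liu, Q.~Lin and Y.~Xu, Lower complexity bounds of first-order methods for affinely constrained composite non-convex problems, arXiv:2502.17770.
\bibitem{PZL} S.~Pan, T.~Zheng and J.~Li, Optimal deterministic first-order oracle complexity for nonconvex-concave minimax optimization, arXiv:2609.14235.
\bibitem{RW} R.~T.~Rockafellar and R.~J-B Wets, {\em Variational Analysis}, Springer, 1998.
\bibitem{Vav} S.~A.~Vavasis, Black-box complexity of local minimization, {\em SIAM J. Optim.} 3 (1993), 60--80.
\bibitem{ZL} J.~Zhang and Z.-Q.~Luo, A proximal alternating direction method of multiplier for linearly constrained nonconvex minimization, {\em SIAM J. Optim.} 30 (2020), 2272--2302.
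\bibitem{Zha} Shengyu Zhang, Tight bounds for randomized and quantum local search, {\em SIAM J. Comput.} 39 (2009), 948--977.
\bibitem{ZHTS} H.~Zhou, A.~Han, A.~Takeda and M.~Sugiyama, The adaptive complexity of finding a stationary point, {\em Conference on Learning Theory}, 2025.
\bibitem{ZZZ} D.~Zhu, L.~Zhao and S.~Zhang, A first-order primal-dual method for nonconvex constrained optimization based on the augmented Lagrangian, arXiv preprint, July 2020.
\end{thebibliography}

\end{document}
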